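\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Hh}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\db}{\bar\partial}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title[Nearly Holomorphic Functions and a Question of Serre]
{Nearly Holomorphic Functions and Non-Stein Manifolds with Vanishing
Dolbeault Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

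\begin{abstract}
Let $X$ be a complex manifold and $\Omega^p$ its sheaf of holomorphic
$p$-forms. Serre asked in 1953 whether the vanishing of
$H^k(X,\Omega^p)$ for all $k\ge1$ and $p\ge0$ forces $X$ to be Stein.
We show that it does not, by constructing a complex manifold of
dimension $40$ with the Dolbeault cohomology of a point. The manifold
is glued from bundles of Cousin groups. On each of them the Dolbeault
complex reduces to a complex of nearly holomorphic forms, where $\db$
is differentiation in the gradient $q$ of a K\"ahler potential. We also
answer the algebraic form of the question. The threefold whose local
functions are the nearly holomorphic functions on the universal
elliptic curve has no higher algebraic Hodge cohomology, and we prove
that it is not Stein.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex manifold, always Hausdorff and second countable.
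If $X$ is Stein, then Cartan's Theorem B gives
\begin{equation}\label{vanish}
H^k(X,\Omega^p)=0,\qquad k\ge1,\quad p\ge0 .
\end{equation}
In other words, every $\db$-closed form of bidegree $(p,k)$ with
$k\ge1$ is $\db$-exact. Serre \cite{Serre} asked whether the converse
holds. Peternell \cite{Peternell} studied the question for surfaces.
It also has an algebraic form, in which $X$ is a smooth variety and
\eqref{vanish} is read in the Zariski topology; see \cite{Hartshorne}.
Mohan Kumar \cite{Kumar} classified the algebraic surfaces satisfying
\eqref{vanish}. J.~Zhang \cite{JZ1,JZ2} studied the threefolds and
constructed examples that are neither affine nor products. To our
knowledge no counterexample has been known to either form of the
question. We give one for each.

Our algebraic example uses the calculus of nearly holomorphic functions of
Shimura \cite{Shimura}, as used by G.~Zhang \cite{GZ} to realize
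relative discrete series. Let $q$ be the holomorphic differential of a
K\"ahler potential. On functions of $q$ with holomorphic coefficients,
the invariant Cauchy--Riemann operator is differentiation in $q$. Since
this operator commutes with symmetries, a problem about $\db$ turns
into a problem about weights of a group. A similar reduction appears in
our analytic example.

The mechanism can be seen on an Inoue surface \cite{Inoue}. This is a
quotient of $\Hh\times\C$ by the integers and a unit $u$ of a cubic
field, and $q=\im z^1$ maps it onto a circle. The fibres are real tori
in which the complex lines $z^1=\mathrm{const}$ are dense, and the
non-constant Fourier modes along them carry no cohomology. What is left
is the de Rham complex in the variable $q$, with coefficients in the
exterior algebra on $dz^1,dz^2,d\bar z^2$. Only two monomials are fixed
by $u$, namely $1$ and $dz^1\wedge dz^2\wedge d\bar z^2$. So the
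Dolbeault cohomology consists of two copies of the cohomology of the
circle. In a non-compact analogue, a unit of norm $-1$ removes the
second copy. The real difficulty is to remove the class of the circle
itself.

For this we let $q$ range over a real manifold that is only locally
diffeomorphic to Euclidean space, and we use four copies of one vector
space. Some copies are divided by a lattice, and in the others we keep
only a small polydisc. Proposition \ref{block} shows that, in the
absence of resonances, the resulting manifold has the cohomology of its
real base. A small polydisc embeds in the quotient by the lattice. Once
two copies have been divided by the lattice they can be interchanged,
and the interchange reverses a circle in the base. We arrange
infinitely many such pieces in a chain so that every class of positive
degree is eventually killed. The result, Theorem \ref{main}, is a
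manifold $Y$ of dimension $40$ with
$$
H^0(Y,\cO)=\C,\qquad H^k(Y,\Omega^p)=0\quad\text{for }(p,k)\ne(0,0).
$$

The last section treats the algebraic question by an example of
dimension three, where the functions are polynomials in $q$ as in
\cite{GZ}. It is independent of Sections 3 and 4.

Thus no condition on the vanishing of Dolbeault groups can produce a
non-constant holomorphic function. We have not tried to minimize the
dimension of $Y$, and we do not decide the analytic question in lower
dimensions, in particular for surfaces.

\section{The Operator $\bar D$ and Functions of $q$}

This section collects the formal rules that we need; see
\cite{Shimura} and \cite[\S2]{GZ}. Let $\Psi$ be a local K\"ahler
potential, let $q=\partial\Psi$, and let $\bar D$ be $\db$ followed by
raising the index with the metric. Then
\begin{equation}\label{Dq}
\bar Dq=\mathrm{Id}.
\end{equation}
A function is \emph{nearly holomorphic} if it is a polynomial in $q$
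with holomorphic coefficients. By \eqref{Dq}, $\bar D$ acts on such
functions as $\partial/\partial q$. Those of degree at most $m$ form
the sheaf $\cN_m=\ker\bar D^{m+1}$.

For $\Psi=2|\im z|^2$ we have $q=-2i\im z$. We drop the constant and
write $q=\im z$. As $q$ is now real, we may allow smooth functions of
$q$ in place of polynomials, and $q$ need only be a local coordinate.
If $\pi:X\to B$ is a smooth map from a complex manifold to a real one
and $\beta$ is a $k$-form on $B$, we write $\beta^\flat$ for the
$(0,k)$-part of $\pi^*\beta$.

\begin{lemma}\label{flat}
The map $\beta\mapsto\beta^\flat$ is multiplicative and
$\db\beta^\flat=(d\beta)^\flat$. Suppose that $\pi$ is locally given by
$q^j=\im z^j$, where the $z^j$ are part of a holomorphic coordinate
system. Then $(dq^j)^\flat=\frac i2\,d\bar z^j$, and the map is
injective if $\pi$ is onto.
\end{lemma}

\begin{proof}
Take the $(0,k+1)$-part of $d\pi^*\beta=\pi^*d\beta$. The formula for
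$(dq^j)^\flat$ is \eqref{Dq} in the present normalization, and the
other assertions are immediate.
\end{proof}

A change of potential adds a holomorphic $1$-form to $q$. If we treat
$q$ as an independent complex variable with this transformation law, we
obtain an affine bundle, called the canonical extension in \cite{GW}.
The nearly holomorphic functions become its fibrewise polynomial
functions. We need the case of rank one.

\begin{lemma}\label{filtration}
Let $Z\to E$ be an algebraic torsor under a line bundle $T^{-1}$, with
class $e\in H^1(E,T^{-1})$. Let $\cN_m$ be the sheaf on $E$ of regular
functions on $Z$ of fibre degree at most $m$. Then $\bar D^m/m!$
identifies $\cN_m/\cN_{m-1}$ with $T^m$, and for $m\ge1$ the extension
$$
0\to T^{m-1}\to\cN_m/\cN_{m-2}\to T^m\to0
$$
has class $\pm me$.
\end{lemma}

\begin{proof}
Under a transition $q\mapsto q+c$, the power $q^m$ becomes
$q^m+mcq^{m-1}$ modulo $\cN_{m-2}$.
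\end{proof}

\begin{example}\label{serre}
On $\C/(\Z\tau+\Z)$ we may take $q=\im z/\im\tau$. Replace $q$ by an
independent variable $v_1$ and put $v_2=z-\tau v_1$. The lattice acts
on $(v_1,v_2)$ by integer translations, so the affine bundle is
biholomorphic to $\C^2/\Z^2\cong(\C^*)^2$. This is Serre's well-known
surface, which is Stein but not affine \cite{Hartshorne}.
\end{example}

\section{Nearly Holomorphic Forms on Bundles of Cousin Groups}

Fix a number field $K$ of degree $11$ with nine real embeddings
$\sigma_1,\dots,\sigma_9$ and two complex ones, $\sigma_{10}$ and
$\sigma_{11}=\bar\sigma_{10}$. For a large prime $P$, such a field is
defined by $P(x^2+1)\prod_{j=1}^9(x-j)+1$, whose reciprocal polynomial
is Eisenstein. The Galois group of the normal closure contains an
$11$-cycle and a transposition, so it is $S_{11}$.

Choose a unit $\eta\in\cO_K$ of infinite order and put $u=-\eta^2$.
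Then $\sigma_j(u)<0$ for $j\le9$, and $u$ has norm $-1$. For
$d\in\Z^{11}$ we write $u^d=\prod_j\sigma_j(u)^{d_j}$, and we put
$\mathbf1=(1,\dots,1)$.

\begin{lemma}\label{indep}
If $u^d$ is a root of unity, then $d=k\mathbf1$ for some $k\in\Z$, and
$u^d=(-1)^k$.
\end{lemma}

\begin{proof}
The vectors $d$ with this property span an $S_{11}$-invariant subspace
of $\Q^{11}$ containing $\mathbf1$. The subspace is proper because $u$
has infinite order. Since $\Q^{11}/\Q\mathbf1$ is irreducible, it
equals $\Q\mathbf1$.
\end{proof}

Let $W=\C^{10}$, with coordinates $z^1,\dots,z^{10}$, and let $K$ act
on $W$ diagonally through $\sigma_1,\dots,\sigma_{10}$. These
embeddings map $\cO_K$ onto a lattice $\Lambda$ in
$\R^9\times\C\subset W$. The quotient $G=W/\Lambda$ is a Cousin group,
with maximal compact subgroup $\T=(\R^9\times\C)/\Lambda$. We put
$$
q:G\to\R^8,\qquad q(z)=(\im z^1,\dots,\im z^8).
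$$
Then $q(uz)=uq(z)$, where $u$ acts on $\R^8$ through
$\sigma_1,\dots,\sigma_8$.

We use four copies of $W$, with variables $z_0,z_1,z_2,z_3$. Set
$$
(n_1,n_2,n_3)=(31,37,41),\qquad \zeta_m=e^{2\pi i/n_m},\qquad\zeta_0=1,
$$
and choose diagonal matrices $\xi_m$ with $e^{\xi_m}=\zeta_mu$ on $W$.
For $s\in\R^3$ we always write
$$
s_0=-s_1-s_2-s_3 .
$$
An element $a\in\Z^3$ acts on $W^4$ by $z_m\mapsto e^{a_m\xi_m}z_m$,
$0\le m\le3$. Finally, let $\Delta\subset W$ be the open polydisc of
radius $\rho$ about $0$. The radius will be chosen in Section 4.

\begin{definition}\label{defblock}
Suppose we are given the following data:
\begin{enumerate}
\item a non-empty set $I\subset\{0,1,2,3\}$, and a subgroup
$\Gamma\subset\Z^3$ such that $\zeta_m^{a_m}=1$ for $m\in I$ and
$a\in\Gamma$;
\item a convex open set $U\subset\R^3$ invariant under the real span
$\Gamma_\R$, and a convex open set $C\subset\R^{8|I|-3}$;
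\item a local diffeomorphism
$\Phi=(\Phi_m)_{m\in I}:U\times C\to(\R^8)^I$ such that
$\Phi_m(s+a,c)=u^{a_m}\Phi_m(s,c)$ for $a\in\Gamma$.
\end{enumerate}
Let $\tilde X$ be the set of all $(s,c,z)$ with $(s,c)\in U\times C$
and
$$
z_m\in G,\quad q(z_m)=\Phi_m(s,c)\quad(m\in I),\qquad
z_m\in e^{s_m\xi_m}\Delta\quad(m\notin I).
$$
The map $(s,c,z)\mapsto z$ is a local diffeomorphism, and we use it to
make $\tilde X$ a complex manifold of dimension $40$. The group
$\Gamma$ acts freely, properly and holomorphically by
$(s,c,z)\mapsto(s+a,c,az)$. We call $X=\tilde X/\Gamma$ a
\emph{block}, with \emph{base} $B=U/\Gamma\times C$.
\end{definition}

By a \emph{monomial} $\mu$ we mean a product, in a fixed order, of
powers of the $z_m^j$ with $m\notin I$, distinct differentials $dz_m^j$
with $0\le m\le3$, and distinct differentials $d\bar z_m^{10}$ with
$m\in I$. For $j\le10$ let $d_{m,j}$ be the total number of factors
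$z_m^j$ and $dz_m^j$ in $\mu$, and let $d_{m,11}$ be the number of
factors $d\bar z_m^{10}$. Put $|d_m|=\sum_jd_{m,j}$. Then
$a^*\mu=\chi_\mu(a)\mu$ for $a\in\Gamma$, where
\begin{equation}\label{char}
\chi_\mu(a)=u^{a_0d_0+a_1d_1+a_2d_2+a_3d_3}
\prod_{m\notin I}\zeta_m^{a_m|d_m|}.
\end{equation}
The block is \emph{non-resonant} if $\chi_\mu$ is non-trivial on
$\Gamma$ for every $\mu\ne1$.

\begin{proposition}\label{block}
Let $X$ be a non-resonant block. Then $H^k(X,\Omega^p)=0$ for $p>0$ and
all $k$, and $\beta\mapsto\beta^\flat$ induces an isomorphism
$$
\ext^k\Gamma_\C^*=H^k(B,\C)\longrightarrow H^k(X,\cO).
$$
\end{proposition}

Here $\Gamma_\C^*=\operatorname{Hom}(\Gamma,\C)$. In particular all
classes are products of the forms $\db\lambda(s)$, with $\lambda$
linear, or sums of such products.

We first remove the non-constant Fourier modes. This step is classical
for Cousin groups \cite{Vogt}. It is used in \cite{OtT} to compute the
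cohomology of the compact manifolds of Oeljeklaus and Toma \cite{OT},
of which the blocks are non-compact relatives.

\begin{lemma}\label{torus}
Regard forms on $X$ as $\Gamma$-invariant forms on $\tilde X$. Those
that are also invariant under translation by $\T^I$ form a subcomplex
with the same cohomology as the Dolbeault complex.
\end{lemma}

\begin{proof}
The characters of $\T$ are
$$
\exp2\pi i\Big(\sum_{j\le9}\sigma_j(\kappa)\operatorname{Re}z^j
+\sigma_{10}(\kappa)z^{10}+\sigma_{11}(\kappa)\bar z^{10}\Big),
$$
where $\kappa$ runs over the inverse different of $K$. The norms of the
non-zero $\kappa$ are bounded away from zero, so
$$
|\sigma_{11}(\kappa)|\ge c\,\big(\max_j|\sigma_j(\kappa)|\big)^{-10}
\qquad(\kappa\ne0)
$$
for some $c>0$. Fix $m\in I$ and expand forms in Fourier series along
the $m$th copy of $\T$. Let $L$ be the derivative
$\partial/\partial\bar z_m^{10}$ acting on coefficients, and let
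$\iota$ be contraction with this vector field. Then $L$ multiplies the
mode $\kappa$ by $2\pi i\sigma_{11}(\kappa)$. The Fourier coefficients
of a smooth form decrease rapidly, locally uniformly with all
derivatives. Hence $L$ is invertible on the smooth forms with average
zero, and on these
$$
\db\,\iota L^{-1}+\iota L^{-1}\db=1.
$$
The group $\Gamma$ commutes with averaging. It multiplies $\iota$ and
$L$ by the same constant, so it commutes with $\iota L^{-1}$. The
$\Gamma$-invariant forms with average zero are therefore an acyclic
direct summand. We remove it for each $m\in I$ in turn.
\end{proof}

Call a $\T^I$-invariant form on $X$ \emph{nearly holomorphic} if
\begin{enumerate}
\item it contains no $d\bar z_m^9$ with $m\in I$ and no $d\bar z_m^j$
with $m\notin I$, and
\item its coefficients are independent of $\im z_m^9$ for $m\in I$, and
holomorphic in $z_m$ for $m\notin I$.
\end{enumerate}
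Locally its coefficients are thus smooth functions of the $q(z_m)$,
$m\in I$, depending holomorphically on the remaining $z_m$.

\begin{lemma}\label{nearly}
The nearly holomorphic forms are a subcomplex with the same cohomology
as the Dolbeault complex.
\end{lemma}

\begin{proof}
Filter the $\T^I$-invariant forms by their degree in the $d\bar z_m^j$
with $m\in I$ and $j\le8$. The filtration is finite and
$\Gamma$-invariant. By Lemma \ref{flat}, the differential on the graded
complex is the de Rham differential in $(\im z_m^9)_{m\in I}\in\R^I$
plus $\db$ in $(z_m)_{m\notin I}$. The point $(s,c)$ is a parameter. In
the variables $e^{-s_m\xi_m}z_m$ the polydisc does not depend on this
parameter. The Poincar\'e lemma on $\R^I$ and the Dolbeault lemma on a
polydisc, both with smooth parameters, show that the inclusion of the
nearly holomorphic forms is a quasi-isomorphism of graded complexes,
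locally over $B$. The graded differential is $C^\infty(B)$-linear, so a
partition of unity gives the same globally. The lemma now follows from
Lemma \ref{torus}.
\end{proof}

We also need a standard consequence of the theory of linear forms in
logarithms \cite{BW}. If $\alpha_1,\dots,\alpha_l$ are non-zero
algebraic numbers, there is a constant $A$ such that, for all integers
$k_1,\dots,k_l$,
\begin{equation}\label{baker}
\alpha_1^{k_1}\cdots\alpha_l^{k_l}=1\quad\text{or}\quad
|\alpha_1^{k_1}\cdots\alpha_l^{k_l}-1|\ge(2+\max_j|k_j|)^{-A}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{block}]
Let $\xi_{m,1},\dots,\xi_{m,10}$ be the entries of $\xi_m$, let
$\xi_{m,11}=\overline{\xi_{m,10}}$, and put
$$
\lambda_\mu(s)=\sum_{m,j}s_md_{m,j}\xi_{m,j}.
$$
Then $e^{\lambda_\mu(a)}=\chi_\mu(a)$ on $\Gamma$, so
$e^{-\lambda_\mu(s)}\mu$ is a form on $X$. Taylor expansion in the
variables $e^{-s_m\xi_m}z_m$, $m\notin I$, writes every nearly
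holomorphic form uniquely as
\begin{equation}\label{series}
\sum_\mu\beta_\mu^\flat\wedge e^{-\lambda_\mu(s)}\mu ,
\end{equation}
where the $\beta_\mu$ are smooth forms on $B$. Let $|\mu|$ be the total
degree of $\mu$. By Cauchy's estimates, the series that occur are those
for which
\begin{equation}\label{conv}
\sum_\mu\|\beta_\mu\|\,\rho_1^{|\mu|}<\infty
\end{equation}
for every $0<\rho_1<\rho$ and every $C^l$-norm on a compact subset of
$B$. We may take these compact sets invariant under the torus
$\Gamma_\R/\Gamma$. By Lemma \ref{flat}, $\db$ acts on \eqref{series}
term by term, through the operator
$$
d_\mu\beta=d\beta-d\lambda_\mu\wedge\beta .
$$

Fix a basis of $\Gamma$. For $\mu\ne1$ choose a basis vector $a$ with
$\gamma:=\chi_\mu(a)^{-1}\ne1$. Regard $a$ as a constant vector field
on $B$. Its flow $F_x$ has period $1$, and Cartan's formula gives
$$
d_\mu\iota_a+\iota_ad_\mu=\mathcal L_a-\lambda_\mu(a).
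$$
The right side has the inverse
$$
R_\mu=\frac1{\gamma-1}\int_0^1e^{-x\lambda_\mu(a)}F_x^*\,dx ,
$$
which commutes with $d_\mu$. In each of the above norms, \eqref{baker}
gives
$$
\|R_\mu\|\le\frac{\max(1,|\gamma|)}{|\gamma-1|}
\le1+\frac1{|\gamma-1|}\le(2+|\mu|)^{A'} ,
$$
with $A'$ independent of $\mu$. So the operators $\iota_aR_\mu$
preserve \eqref{conv}. Together they form a contracting homotopy for
the subcomplex $\beta_1=0$. The complementary summand, $\mu=1$, has
$p=0$ and is the de Rham complex of $B$. Since $U$ and $C$ are convex,
$B$ is homotopy equivalent to $\Gamma_\R/\Gamma$.
\end{proof}

\section{A Manifold with the Dolbeault Cohomology of a Point}

In this section we glue infinitely many blocks. The next lemma lists
the ones that will occur. Indices in $\{1,2,3\}$ are read cyclically,
and $e_1,e_2,e_3$ is the standard basis of $\Z^3$.

\begin{lemma}\label{nonres}
A block is non-resonant in each of the following cases.
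\begin{enumerate}
\item $I=\{0\}$ and $\Gamma\supset\Z^3\cap\ker\ell$, where the linear
form $\ell$ is a cyclic permutation of $(1,0,-2)$ or of $(1,-2,1)$.
\item $I=\{0\}$ or $I=\{0,m\}$, and $\Gamma=n_m\Z^3$, where
$m\in\{1,2,3\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\chi_\mu$ is trivial on $\Gamma$. By \eqref{char} and
Lemma \ref{indep},
\begin{equation}\label{res1}
\sum_{k=1}^3a_k(d_k-d_0)\in\Z\mathbf1\qquad(a\in\Gamma),
\end{equation}
and the first factor in \eqref{char} is $\pm1$. The $n_k$ are distinct
odd primes, so
\begin{equation}\label{res2}
n_k\ \text{ divides }\ a_k|d_k|\qquad(a\in\Gamma,\ k\notin I).
\end{equation}
For $k\in I$ the entries of $d_k$ are $0$ or $1$. For $k\notin I$ they
are non-negative, and the last one is $0$. Put
$\delta=d_0-d_{0,11}\mathbf1$, so that $\delta_{11}=0$ and
$\delta_j\le1$.

(1) Comparing last entries in \eqref{res1} gives
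$\sum_ka_k(d_k-\delta)=0$ on $\Z^3\cap\ker\ell$. As $\ell$ is
primitive, there are integers $t_j$ with
$$
d_{k,j}=\delta_j+t_j\ell_k\qquad(k=1,2,3).
$$
The form $\ell$ has coefficients of both signs and $d_{k,j}\ge0$, so
$|t_j|\le\delta_j\le1$. Hence $d_{k,j}\le3$ and $|d_k|\le30$. Now
$\Gamma$ contains a cyclic permutation $a$ of $(2,2,1)$ or of
$(1,1,1)$. Thus \eqref{res2} forces $d_1=d_2=d_3=0$. It follows that
$\delta=0$, so $d_0$ is $0$ or $\mathbf1$. In the second case
$\chi_\mu(a)=(-1)^{a_0}=-1$. Therefore $\mu=1$.

(2) Here \eqref{res1} says that $d_k-d_0\in\Z\mathbf1$ for all $k$. For
$k\ne0,m$ this gives $d_k=\delta$, so $|d_k|\le10$, and then $d_k=0$ by
\eqref{res2}. Hence $d_0=\epsilon_0\mathbf1$ and
$d_m=\epsilon_m\mathbf1$ with $\epsilon_0,\epsilon_m\in\{0,1\}$, and
$$
\chi_\mu(a)=(-1)^{\epsilon_0a_0+\epsilon_ma_m}.
$$
The parities of $a_0$ and $a_m$ are independent on $n_m\Z^3$. Again
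$\mu=1$.
\end{proof}

We begin with one large block. Identify $\R^8$ with $\C^4$, and let
$|u|=-u$, a positive diagonal matrix on $\R^8$. For $s\in\R^3$,
$t\in\R$ and $r\in[1,2]^4$ put
$$
\phi(s,t,r)=|u|^{s_0}e^{\pi is_0}
\big(r_1e^{2\pi iNs_1},\,r_2e^{2\pi iNs_2},\,r_3e^{2\pi iNs_3},\,
r_4e^{2\pi it}\big),
$$
where $N$ is a positive integer. Then $\phi(s+a,t,r)=u^{a_0}\phi(s,t,r)$
for $a\in\Z^3$, and $\phi$ has period $1$ in $t$.

For large $N$ the differential of $\phi$ is everywhere invertible. To
see this, multiply the Jacobian matrix on the left by the inverse of
$|u|^{s_0}e^{\pi is_0}$, and divide the three $s$-columns by $N$. The
result is the Jacobian matrix of polar coordinates on $\C^4$, up to an
error which is uniformly $O(1/N)$. Fix such an $N$, and let $X_0$ be
the block with
$$
I=\{0\},\quad\Gamma=\Z^3,\quad U=\R^3,\quad C=(0,1)\times(1,2)^4,
\quad\Phi=\phi .
$$

Next fix $m\in\{1,2,3\}$ and write $n=n_m$. To divide the $m$th copy of
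$W$ by $\Lambda$ we must get rid of $\zeta_m$, that is, pass to the
subgroup $n\Z^3$. This can be done inside $X_0$. Let
$$
\omega(s)=\sum_{k=1}^3\epsilon^ke^{2\pi is_k/n}\in\C=\R^2,
$$
with $\epsilon>0$ small. For $a\in\Z^3\setminus n\Z^3$ the difference
$\omega(s+a)-\omega(s)$ is bounded away from $0$, because its first
non-zero term dominates the others. Let $R_m$ be the product of a
sufficiently small disc about $(\frac32,\frac32)$ with $(1,2)^2$. Then
$$
\psi(s,t,r)=\big(s,\,t,\,r+(\omega(s),0,0)\big)
$$
induces an open embedding of $\R^3/n\Z^3\times(0,1)\times R_m$ into the
base of $X_0$. The part of $X_0$ above its image is a block $O^m$, with
$$
I=\{0\},\quad\Gamma=n\Z^3,\quad U=\R^3,\quad C=(0,1)\times R_m,\quad
\Phi=\varphi:=\phi\circ\psi .
$$

\begin{proposition}\label{cap}
If $\rho$ is small enough, there are an integer $L>0$, a block
$\hat Q^m$ with $I=\{0,m\}$ and base
$$
\R^3/n\Z^3\times(-L-1,L+1)\times R_m\times\{\text{a ball in }\R^8\},
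$$
and a free holomorphic involution $g$ of $\hat Q^m$ preserving $r$,
with the following properties.
\begin{enumerate}
\item $O^m$ embeds as an open subset of $\hat Q^m$ by a holomorphic map
which preserves $s$ and $r$ and adds $L$ to $t$. The composite map to
$Q^m=\hat Q^m/g$ is also an open embedding.
\item $H^k(Q^m,\Omega^p)=0$ for $p>0$, and restriction to $O^m$
identifies $H^k(Q^m,\cO)$ with the subspace
$\ext^k(\C^3/\C e_m)^*$ of $\ext^k(\C^3)^*$. The same holds if $r_4$ is
restricted to an open interval.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w$ be the reflection of $\R^3$ which interchanges $s_0$ and $s_m$
and preserves $s_{m+1}$ and $s_{m+2}$. Thus $we_m=-e_m$. Put
$h=n(e_{m+1}-e_{m+2})$. Then $wh=h$ and $h_0=h_m=0$. For
$b=(s,t,r)\in\R^3\times\R\times R_m$ define
$$
\gamma(b)=(ws+h/2,\,-t,\,r),\qquad\varphi'=\varphi\circ\gamma .
$$
Both $\varphi$ and $\varphi'$ are local diffeomorphisms of period $1$
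in $t$. Translation of $s$ by $a\in n\Z^3$ multiplies them by $u^{a_0}$
and $u^{a_m}$ respectively. Since $\gamma^2$ is translation by $h$, we
have $\varphi'\circ\gamma=\varphi$.

Choose a smooth function $\vartheta$ on $\R$ with $\vartheta(t)=0$ for
$t\ge1$ and $\vartheta(-t)=\frac\pi2-\vartheta(t)$, and let
$\theta=\vartheta(t/L)$. For $x\in\R^8$, regarded as a tangent vector
at $b$, put
\begin{align*}
\Phi_0(b,x)&=\cos\theta\;\varphi(b)-\sin\theta\;d\varphi_b(x),\\
\Phi_m(b,x)&=\sin\theta\;\varphi'(b)+\cos\theta\;d\varphi'_b(x).
\end{align*}
At $x=0$ the differential of $\Phi=(\Phi_0,\Phi_m)$ is
$$
\begin{pmatrix}d\varphi_b&0\\0&d\varphi'_b\end{pmatrix}
\left[\begin{pmatrix}\cos\theta&-\sin\theta\\
\sin\theta&\cos\theta\end{pmatrix}+O(1/L)\right].
$$
The error is uniform, because $d\varphi_b^{-1}\varphi(b)$ and
$(d\varphi'_b)^{-1}\varphi'(b)$ are periodic in $(s,t)$ and continuous
for $r\in\overline{R_m}$. Fix an integer $L$ so large that this
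differential is invertible. By equivariance and compactness, $\Phi$ is
then a local diffeomorphism for $|t|<L+1$ and $x$ in a small ball. We
take the ball with respect to a norm invariant under the linear
involution $d\gamma$. These data define $\hat Q^m$.

Put $x'=-d\gamma(x)$. The map $\gamma$ replaces $\theta$ by
$\frac\pi2-\theta$, so
$$
\Phi_0(\gamma b,x')=\Phi_m(b,x),\qquad\Phi_m(\gamma b,x')=\Phi_0(b,x).
$$
We may therefore define $g$ by $(b,x)\mapsto(\gamma b,x')$ together
with
$$
z_0\leftrightarrow z_m,\qquad
z_k\mapsto e^{h_k\xi_k/2}z_k\quad(k\ne0,m).
$$
This map is holomorphic. It conjugates $a\in n\Z^3$ to $wa$, and its
square is the action of $h$. So it induces an involution of $\hat Q^m$.
The involution has no fixed point, since it moves $s_{m+1}\in\R/n\Z$ by
$n/2$.

For $t>L$ we have $\Phi(b,x)=(\varphi(b),d\varphi'_b(x))$. We map a
point $(b,z)$ of $O^m$ to $\hat Q^m$ by adding $L$ to $t$, reducing
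$z_m$ modulo $\Lambda$, and setting
$$
x=(d\varphi'_b)^{-1}q(z_m).
$$
This rule commutes with $n\Z^3$, so we need only consider $s$ in a
compact set. For small $\rho$, the vector $x$ then lies in the chosen
ball, and $e^{s_m\xi_m}\Delta$ injects into $G$. We obtain a
holomorphic open embedding. Its image lies in $\{t>L\}$, which $g$ maps
to $\{t<-L\}$. This proves (1).

By Lemma \ref{nonres}(2) and Proposition \ref{block}, both $\hat Q^m$
and $O^m$ have cohomology $\ext(\C^3)^*$, concentrated in $p=0$, and
restriction is the identity. The cohomology of $Q^m$ is the
$g$-invariant part. Now $g$ acts through the reflection $w$, whose
invariants are $\ext(\C^3/\C e_m)^*$. Restricting $r_4$ changes nothing
in this argument. This proves (2).
\end{proof}

Fix $\rho$ small enough for $m=1,2,3$. For $\nu=1,2,\dots$ define, with
subscripts read cyclically,
\begin{equation}\label{ell}
\ell_\nu(s)=\begin{cases}
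s_\nu-2s_{\nu+2},&\nu\text{ odd},\\
s_\nu-2s_{\nu+1}+s_{\nu+2},&\nu\text{ even},\end{cases}
\qquad\Gamma_\nu=\Z^3\cap\ker\ell_\nu .
\end{equation}
Choose open intervals $A_1,A_1',A_2,A_2',\dots$ in $(1,2)$ such that
two of them meet exactly when they are adjacent in this list. We use
the following pieces.
\begin{itemize}
\item $V_\nu\subset X_0$ is given by $r_4\in A_\nu$. It is a block with
group $\Z^3$.
\item $E_\nu\subset X_0$ is given by $r_4\in A_\nu'$ and
$\operatorname{dist}(\ell_\nu(s),\Z)<\frac14$. It is a block with group
$\Gamma_\nu$ and $U=\{|\ell_\nu|<\frac14\}$. So are $E_\nu\cap V_\nu$
and $E_\nu\cap V_{\nu+1}$.
\item $O_\nu\subset V_\nu$ and $Q_\nu$ are the parts of $O^m$ and $Q^m$
where $r_4\in A_\nu$, with $m\equiv\nu$ modulo $3$.
\end{itemize}
Let $Y_0=\bigcup_\nu(V_\nu\cup E_\nu)$, an open subset of $X_0$. Define
$Y$ by gluing every $Q_\nu$ to $Y_0$ along $O_\nu$.

\begin{lemma}
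The space $Y$ is Hausdorff, and hence a complex manifold of dimension
$40$.
\end{lemma}

\begin{proof}
The $Q_\nu$ are disjoint open subsets of $Y$. It is therefore enough to
show that a sequence in $O_\nu$ which converges both in $Y_0$ and in
$Q_\nu$ has its limit in $O_\nu$. After passing to a subsequence, it
converges in the double cover of $Q_\nu$. So its coordinates
$s\in\R^3/n\Z^3$ and $r\in R_m$ converge, and the limit has
$r_4\in A_\nu$. Convergence in $Y_0$ shows that its coordinate $t$
converges in $(0,1)$. Thus the limit in $Y_0$ lies above the base of
$O_\nu$, and so belongs to $O_\nu$.
\end{proof}

Put $P_\nu=V_\nu\cup Q_\nu$ and $M_\nu=\C^3/\C e_\nu$. All our blocks
are non-resonant by Lemma \ref{nonres}. By Proposition \ref{block},
restriction from $V_\nu$ to $O_\nu=V_\nu\cap Q_\nu$ is an isomorphism
on every $H^k(\,\cdot\,,\Omega^p)$. The Mayer--Vietoris sequence and
Proposition \ref{cap} then give
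\begin{equation}\label{Pnu}
H^k(P_\nu,\cO)=\ext^kM_\nu^*,\qquad H^k(P_\nu,\Omega^p)=0\quad(p>0).
\end{equation}
The restriction maps from $P_\nu$ and $P_{\nu+1}$ to their
intersections with $E_\nu$ are induced by the projections of
$\Gamma_\nu\otimes\C$ to $M_\nu$ and $M_{\nu+1}$. The first projection
is an isomorphism, since $\ell_\nu(e_\nu)=1$. Composing its inverse
with the second gives a linear map $T_\nu:M_\nu\to M_{\nu+1}$.

\begin{lemma}\label{nil}
Any four consecutive maps $T_\nu$ have composite zero.
\end{lemma}

\begin{proof}
Use the coordinates $(x,y)=(s_{\nu+1},s_{\nu+2})$ on $M_\nu$. By
\eqref{ell}, $T_\nu(x,y)$ equals $(y,2y)$ for odd $\nu$ and $(y,2x-y)$
for even $\nu$. Starting from an odd index we get
$$
(x,y)\mapsto(y,2y)\mapsto(2y,0)\mapsto(0,0).
$$
Any four consecutive maps include three of this form.
\end{proof}

Now cover $Y$ by the two disjoint unions $\bigsqcup P_\nu$ and
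$\bigsqcup E_\nu$, and apply Mayer--Vietoris again. For $p>0$ the two
sets and their intersection have no cohomology, so neither has $Y$.

Let $p=0$. Restriction from $E_\nu$ to $E_\nu\cap V_\nu$, and to
$E_\nu\cap V_{\nu+1}$, is an isomorphism on cohomology. Cancelling
these terms and using \eqref{Pnu}, we obtain an exact sequence
$$
\cdots\to H^k(Y,\cO)\to\prod_{\nu\ge1}\ext^kM_\nu^*
\xrightarrow{\ 1-S_k\ }\prod_{\nu\ge1}\ext^kM_\nu^*
\to H^{k+1}(Y,\cO)\to\cdots,
$$
where $(S_k\alpha)_\nu=T_\nu^*\alpha_{\nu+1}$. For $k\ge1$ we have
$S_k^4=0$ by Lemma \ref{nil}, so $1-S_k$ is bijective. For $k=0$ the
map is $(\alpha_\nu)\mapsto(\alpha_\nu-\alpha_{\nu+1})$, which is onto
and has the constant sequences as its kernel. This proves our main
result.

\begin{theorem}\label{main}
The complex manifold $Y$ has dimension $40$ and satisfies
$$
H^0(Y,\cO)=\C,\qquad H^k(Y,\Omega^p)=0\quad\text{for }(p,k)\ne(0,0).
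$$
In particular $Y$ is connected and satisfies \eqref{vanish}. It has no
non-constant holomorphic function, so it is not Stein.
\end{theorem}

\begin{remark}
By the K\"unneth formula, $Y\times\C^l$ also satisfies \eqref{vanish}.
So Serre's question has a negative answer in every dimension at least
$40$.
\end{remark}

\begin{remark}
Killing the homology of each stage in a later stage is an old device in
topology. Our model was the exhaustion of a contractible $3$-manifold
by solid tori, as in Whitehead's manifold \cite{Wh} and in the collapse
of $\R^3$ due to Cheeger and Gromov.
\end{remark}

\section{An Algebraic Example: The Universal Elliptic Curve}

We now let $\tau$ vary in Example \ref{serre}. Let
$\Gamma\subset SL_2(\Z)$ be the principal congruence subgroup of level
$3$. Let $S=\Gamma\backslash\Hh$, a smooth affine curve, and let
$f:E\to S$ be the universal elliptic curve.

The function $q=\im z/\im\tau$ increases by $m$ under
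$z\mapsto z+m\tau+n$. Under
$(\tau,z)\mapsto\big(\frac{a\tau+b}{c\tau+d},\frac z{c\tau+d}\big)$ it
becomes $(c\tau+d)q-cz$. In the variables $v_1,v_2$ of Example
\ref{serre}, the second rule reads
$$
(v_1,v_2)\mapsto(dv_1-cv_2,\,-bv_1+av_2).
$$
So the affine bundle over $E$ defined by $q$ is
$$
Z=\Gamma\backslash\big(\Hh\times\C^2/\Z^2\big).
$$

This is the universal vector extension of $E$, and its algebraic
structure is classical. Let $\wp$ and $\zeta$ be the Weierstrass
functions of $\Z\tau+\Z$, and let $\eta_1=\zeta(z+1)-\zeta(z)$. By
Legendre's relation, the expression
$$
\alpha=\big(\zeta(z)-\eta_1z+2\pi iv_1\big)\,dz
$$
is invariant as a relative $1$-form. We take $\alpha$ as fibre
coordinate away from the zero section, and
$\alpha+\frac{\wp'}{2\wp}dz$ as fibre coordinate away from $\{\wp=0\}$.
This makes $Z$ an algebraic torsor under $T^{-1}$, where $T=T_{E/S}$.
Its class $e$ is non-zero on every fibre of $f$, because no elliptic
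function has a single simple pole.

\begin{theorem}\label{alg}
The smooth algebraic threefold $Z$ satisfies \eqref{vanish} in the
Zariski topology. Every holomorphic function on $Z$ comes from $S$. In
particular $Z$ is not Stein.
\end{theorem}

\begin{proof}
The line bundle $T$ is pulled back from $S$. We claim that
$R^1f_*\cN_m\to R^1f_*T^m$ is an isomorphism for every $m$, and that
$R^1f_*\cN_{m-1}\to R^1f_*\cN_m$ is zero. This is clear for $m=0$.
Assume it for $m-1$. By Lemma \ref{filtration}, the connecting map
$$
f_*T^m\to R^1f_*\cN_{m-1}\cong R^1f_*T^{m-1}
$$
is multiplication by $\pm me$, which is an isomorphism of line bundles.
The long exact sequence gives the claim for $m$.

Since $Z\to E$ is affine, passage to the direct limit shows that
$\cO_Z$ has no higher direct images on $S$. As $S$ is affine, a vector
bundle pulled back from $S$ has no higher cohomology on $Z$. Now
$\Omega^1_Z$ has a filtration with quotients the pull-backs of
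$\Omega^1_S$, $T^{-1}$ and $T$. So every $\Omega_Z^p$ is filtered by
bundles pulled back from $S$, and \eqref{vanish} follows.

Let $F$ be holomorphic on $Z$, and expand
$$
F=\sum_{\kappa\in\Z^2}c_\kappa(\tau)e^{2\pi i\kappa\cdot v}.
$$
We show that $c_\kappa=0$ for $\kappa\ne0$. The norm
$\|y\|_\tau=|y_1\tau+y_2|/\sqrt{\im\tau}$ on $\R^2$ is
$\Gamma$-invariant. The dual norm of $\kappa$ is
$$
\|\kappa\|_\tau^*=|\kappa_1-\kappa_2\tau|/\sqrt{\im\tau}
=(\im\gamma\tau)^{-1/2},
$$
where $\gamma\in SL_2(\R)$ has bottom row $(-\kappa_2,\kappa_1)$.

The surface $S$ is complete and has finite hyperbolic area. So it
contains a smoothly bounded domain $S_0\Subset S$ on which the first
Dirichlet eigenvalue $\epsilon$ of half the Laplacian is less than
$\frac1{32}$. Let $\tilde S_0\subset\Hh$ be its preimage. The set where
$\tau\in\tilde S_0$ and $\|\im v\|_\tau\le1$ is relatively compact in
$Z$, so $|F|\le M$ there for some $M$. Cauchy's estimate gives
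$$
h(\tau):=\log M-\log|c_\kappa(\tau)|\ge2\pi\|\kappa\|^*_\tau
\qquad(\tau\in\tilde S_0).
$$

Suppose that $c_\kappa(\tau_0)\ne0$ for some $\tau_0\in\tilde S_0$.
Then $h$ is a positive superharmonic function on $\tilde S_0$, finite
at $\tau_0$. Let $\tau_t$ be hyperbolic Brownian motion starting at
$\tau_0$, and let $\mathbf t$ be its exit time from $\tilde S_0$.
Comparison with the first eigenfunction of $S_0$ gives
$$
\mathbb P(\mathbf t>t)\ge c\,e^{-\epsilon t}
$$
for some $c>0$. Also
$\log\im\gamma\tau_t=\log\im\gamma\tau_0+B_t-t/2$, where $B_t$ is a
standard real Brownian motion. Hence
$\|\kappa\|^*_{\tau_t}\ge e^{t/8}\|\kappa\|^*_{\tau_0}$ outside the
event $\{B_t>t/4\}$, whose probability is at most $e^{-t/32}$. By
superharmonicity,
$$
h(\tau_0)\ge\mathbb E\big[h(\tau_t);\,\mathbf t>t\big]
\ge2\pi\|\kappa\|^*_{\tau_0}\,e^{t/8}
\big(c\,e^{-\epsilon t}-e^{-t/32}\big).
$$
The right side tends to infinity with $t$, a contradiction. So
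$c_\kappa$ vanishes on $\tilde S_0$, and therefore on $\Hh$.
\end{proof}

\begin{remark}
The vanishing part of Theorem \ref{alg} is essentially known. See
\cite{Coleman,Laumon} for universal vector extensions, and \cite{JZ2}
for threefolds fibred by Serre's surface. What we add is the failure of
Steinness. The fibration $Z\to S$ is an analytic bundle with Stein base
and Stein fibre, of the type studied over annuli by C\oe ur\'e and Loeb
\cite{CL} and by Oeljeklaus and Zaffran \cite{OZ}. We make no claim
about the analytic cohomology of $Z$ in positive degrees.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BW} A. Baker and G. W\"ustholz, \emph{Logarithmic forms and
group varieties}, J. Reine Angew. Math. \textbf{442} (1993).

\bibitem{CL} G. C\oe ur\'e and J.-J. Loeb, \emph{A counterexample to the
Serre problem with a bounded domain of $\C^2$ as fiber}, Ann. of Math.
\textbf{122} (1985).

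\bibitem{Coleman} R. Coleman, \emph{Duality for the de Rham cohomology
of an abelian scheme}, Ann. Inst. Fourier \textbf{48} (1998).

\bibitem{GW} D. Greb and M. L. Wong, \emph{Canonical complex extensions
of K\"ahler manifolds}, J. London Math. Soc. \textbf{101} (2020).

\bibitem{Hartshorne} R. Hartshorne, \emph{Ample subvarieties of
algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem{Inoue} M. Inoue, \emph{On surfaces of class $VII_0$}, Invent.
Math. \textbf{24} (1974).

\bibitem{Laumon} G. Laumon, \emph{Transformation de Fourier
g\'en\'eralis\'ee}, preprint, 1996.

\bibitem{Kumar} N. Mohan Kumar, \emph{Affine-like surfaces},
J. Algebraic Geom. \textbf{2} (1993).

\bibitem{OT} K. Oeljeklaus and M. Toma, \emph{Non-K\"ahler compact
complex manifolds associated to number fields}, Ann. Inst. Fourier
\textbf{55} (2005).

\bibitem{OZ} K. Oeljeklaus and D. Zaffran, \emph{Steinness of bundles
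with fiber a Reinhardt bounded domain}, Bull. Soc. Math. France
\textbf{134} (2006).

\bibitem{OtT} A. Otiman and M. Toma, \emph{Hodge decomposition for
Cousin groups and Oeljeklaus--Toma manifolds}, Ann. Sc. Norm. Super.
Pisa Cl. Sci. \textbf{22} (2021).

\bibitem{Peternell} Th. Peternell, \emph{Hodge-Kohomologie und
Steinsche Mannigfaltigkeiten}, in: Complex Analysis, Aspects of Math.
E17, Vieweg, 1991.

\bibitem{Serre} J.-P. Serre, \emph{Quelques probl\`emes globaux
relatifs aux vari\'et\'es de Stein}, Colloque sur les fonctions de
plusieurs variables, Bruxelles, 1953.

\bibitem{Shimura} G. Shimura, \emph{On a class of nearly holomorphic
automorphic forms}, Ann. of Math. \textbf{123} (1986).

\bibitem{Vogt} C. Vogt, \emph{Line bundles on toroidal groups},
J. Reine Angew. Math. \textbf{335} (1982).

\bibitem{Wh} J. H. C. Whitehead, \emph{A certain open manifold whose
group is unity}, Quart. J. Math. \textbf{6} (1935).

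\bibitem{GZ} G. Zhang, \emph{Nearly holomorphic functions and relative
discrete series of weighted $L^2$-spaces on bounded symmetric domains},
J. Math. Kyoto Univ. \textbf{42} (2002).

\bibitem{JZ1} J. Zhang, \emph{Threefolds with vanishing Hodge
cohomology}, Trans. Amer. Math. Soc. \textbf{357} (2005).

\bibitem{JZ2} J. Zhang, \emph{There exist nontrivial threefolds with
vanishing Hodge cohomology}, Michigan Math. J. \textbf{54} (2006).

\end{thebibliography}

\end{document}
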